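\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\len}{length}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\title{The zero-divisor problem for restricted Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the analogue of Kaplansky's zero-divisor problem for restricted Lie algebras (Dniester Notebook, Problem 3.59), and show that its answer is determined by the ground field. Over an algebraically closed field of positive characteristic, the restricted envelope of any restricted Lie algebra without non-zero $p$-algebraic elements is a domain, and it even embeds into a division ring. Over every other field of positive characteristic we construct a finitely generated, graded, nilpotent counterexample.
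\end{abstract}

\maketitle

\section{Introduction}

The restricted envelope $u(\g)$ of a restricted Lie algebra $\g$ in characteristic $p>0$ goes back to Jacobson (see \cite[Ch.~V]{jac}). In many respects it is closer to a modular group algebra than to the ordinary enveloping algebra $U(\g)$. The latter is always a domain, and it embeds into a division ring by a theorem of Cohn \cite{cohn} (see also Lichtman \cite{licht}). In contrast, $u(\g)$ has zero divisors as soon as $\g$ contains a non-zero $p$-algebraic element, that is, an element whose iterated $p$-powers are linearly dependent. We call $\g$ torsion-free if there is no such element.

Is $u(\g)$ a domain whenever $\g$ is torsion-free? This is Problem 3.59 of the Dniester Notebook \cite{dniester}, and it is recorded as open by Siciliano and Usefi \cite[\S3]{su}. It is the Lie version of Kaplansky's zero-divisor conjecture for groups. Recent preprints disprove that conjecture over $\F_2$ \cite{oai}, and then over all fields of positive characteristic \cite{ivanov}; moreover, a group algebra can be a domain without embedding into a division ring \cite{md}. The closest positive result known to us concerns a different category. Aubry and Lemaire \cite{al} characterized the graded Lie superalgebras whose enveloping algebra is a domain by the absence of non-zero odd elements with $[x,x]=0$ over the algebraic closure.

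Our starting point is Blumer's work on graph Lie algebras \cite{blumer}, where the non-linearity of the $2$-map makes the structure of an algebra with a fixed presentation depend on the field. In particular, it is observed in \cite[\S4]{blumer} that a quadratic restricted Lie algebra may be torsion-free over $\F_2$ and acquire torsion over $\F_4$. We show that such hidden torsion can produce zero divisors over the smaller field, and that it is the only obstruction. This solves the problem over every field.

\begin{thm}\label{thm:A}
Let $k$ be a field of characteristic $p>0$. Then the following are equivalent:
\begin{enumerate}
\item The field $k$ is algebraically closed.
\item For every torsion-free restricted Lie $k$-algebra $\g$, the ring $u(\g)$ embeds into a division ring.
\item For every torsion-free restricted Lie $k$-algebra $\g$, the ring $u(\g)$ is a domain.
\item Statement (3) holds for those $\g$ that are finitely generated, positively graded, and nilpotent of class at most $p$.
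\end{enumerate}
\end{thm}

The counterexamples are short, and most of the paper is concerned with the positive part. It requires no finiteness or grading assumption, and only one-dimensional subalgebras have to be tested.

\begin{thm}\label{thm:B}
Let $\g$ be a restricted Lie algebra over an algebraically closed field $k$ of characteristic $p>0$. Then the following are equivalent:
\begin{enumerate}
\item No non-zero $x\in\g$ satisfies $x^{[p]}\in kx$.
\item The restricted Lie algebra $\g$ is torsion-free.
\item The ring $u(\g)$ is a domain.
\item The ring $u(\g)$ embeds into a division ring.
\end{enumerate}
\end{thm}

An equation $ab=0$ in $u(\g)$ uses the relations $v^p=v^{[p]}$ only for $v$ in a finite-dimensional subspace $V$. Let $H_V$ be the quotient of $U(\g)$ by these relations. A finitely generated $H_V$-module $N$ has a multiplicity $e(N)$, and $e(H_V)=p^{\dim V}$ (see \S\ref{sec:partial}). We deduce Theorem~\ref{thm:B} from the following integrality statement.

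\begin{thm}\label{thm:C}
Let $k$ be algebraically closed, and let $V\subseteq\g$ be a subspace of finite dimension $r$ containing no non-zero $v$ with $v^{[p]}\in kv$. Then $p^r$ divides $e(N)$ for every finitely generated $H_V$-module $N$.
\end{thm}

For the proof we regard $V^{p-1}$ as a space of jets, on which $N$ defines a differential operator. The Hilbert series of this space takes the value $p^{-r}$ at a primitive $p$th root of unity. We compare two degenerations of the operator. The first computes $e(N)$. The second is governed by a vector field that is nowhere proportional to the Euler field, and this forces an integral value at the root of unity.

\section{Restricted Lie algebras and their envelopes}

Throughout, $k$ is a field of characteristic $p>0$, and unadorned tensor products are over $k$. We fix a primitive $p$th root of unity $\zeta\in\mathbb C$, and put $\Phi(\lambda)=1+\lambda+\dots+\lambda^{p-1}$.

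\subsection{Restricted Lie algebras}
We refer to \cite{jac,sf} for the following facts. For $x\in\g$, the element $\xi(x)=x^p-x^{[p]}$ is central in $U(\g)$, and $\xi$ is $p$-semilinear. The \textbf{restricted envelope} $u(\g)$ is the quotient of $U(\g)$ by all the $\xi(x)$. It is free, on either side, over the envelope of any restricted subalgebra. The sum of a $p$-map and a $p$-semilinear map with central values is again a $p$-map.

\begin{defin}
A restricted Lie algebra is \textbf{torsion-free} if $x,x^{[p]},x^{[p]^2},\dots$ are linearly independent for each non-zero element $x$.
\end{defin}

For positively graded algebras this amounts to the absence of non-zero $p$-nilpotent elements, which is the definition used in \cite{blumer}. A \textbf{free abelian} restricted Lie algebra is the span of the elements $c_i^{p^j}$, $j\geq0$, in a polynomial ring $k[c_i]$. It is clearly torsion-free.

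We shall need Jacobson's formula in the following form. Let $a,b$ be elements of an associative $\F_p$-algebra, and put $b_j=(\ad a)^jb$. Then
\begin{equation}\label{eq:jac}
(a+b)^p=a^p+b^p+b_{p-1}+\ell(b_0,\dots,b_{p-2}),
\end{equation}
where $\ell$ is a universal Lie polynomial without linear terms, homogeneous of degree $p$ when $b_j$ is given degree $j+1$. Indeed, $(a+b)^p-a^p-b^p$ is a Lie polynomial of degree $p$ in $a$ and $b$, hence a Lie polynomial in the $b_j$, and its part linear in $b$ is
\begin{equation}\label{eq:ad}
\sum_{i=0}^{p-1}a^{p-1-i}ba^i=(\ad a)^{p-1}b.
\end{equation}

\subsection{Partial envelopes and multiplicities}\label{sec:partial}
Let $V\subseteq\g$ be a subspace with basis $v_1,\dots,v_r$. Put $S=\Sym(\g)$ and $\mf p=VS$. The local ring $S_{\mf p}$ is Noetherian, even if $\dim\g=\infty$. The \textbf{partial envelope} associated to $V$ is
\[H_V=U(\g)/(\xi(v_1),\dots,\xi(v_r)).\]
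By the Poincar\'e--Birkhoff--Witt theorem, $U(\g)$ is free over $k[\xi(v_1),\dots,\xi(v_r)]$ on the ordered monomials in which each $v_i$ has exponent less than $p$. Hence $\gr H_V=S/(v_1^p,\dots,v_r^p)$, and $\g$ embeds into $H_V$.

We recall the usual device for comparing filtrations. Let $B$ be a graded ring with a central homogeneous element $t$. Let $\Lambda'\subseteq\Lambda$ be finitely generated graded $B$-modules on which $t$ is injective, with $t^n\Lambda\subseteq\Lambda'$. Put $\Lambda_i=\Lambda'+t^i\Lambda$ and $Q_i=\Lambda_i/\Lambda_{i+1}$, so that $\Lambda_0=\Lambda$ and $\Lambda_n=\Lambda'$. Then there are exact sequences of finitely generated $B/tB$-modules
\begin{equation}\label{eq:lattice}
0\to Q_i\xrightarrow{\ t\ }\Lambda_{i+1}/t\Lambda_{i+1}\to\Lambda_i/t\Lambda_i\to Q_i\to0 .
\end{equation}

Let $N$ be a finitely generated $H_V$-module. A \textbf{lattice} of $N$ is a finitely generated graded submodule $\Lambda$ of $N[t^{\pm1}]$, over the algebra generated by $t$ and $t\g$, such that $\Lambda[t^{-1}]=N[t^{\pm1}]$. Then $\Lambda/t\Lambda$ is a finitely generated $S$-module killed by the $v_i^p$. The \textbf{multiplicity} of $N$ is
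\[e(N)=\len_{S_{\mf p}}(\Lambda/t\Lambda)_{\mf p}.\]
It does not depend on $\Lambda$, as one sees by comparing two lattices with their sum through \eqref{eq:lattice}. For the lattice generated by a finite-dimensional generating subspace of $N$, the quotient $\Lambda/t\Lambda$ is the usual graded module $\gr N$.

\begin{lem}\label{lem:mult}
The multiplicity is additive on direct sums, and has the following properties.
\begin{enumerate}
\item $e(H_V)=p^r$, and $e(H_V/H_Va)<p^r$ for every non-zero $a\in H_V$.
\item If $N_1\to N_2\to N_3\to0$ is an exact sequence of finitely generated modules, then $e(N_3)\leq e(N_2)\leq e(N_1)+e(N_3)$.
\end{enumerate}
\end{lem}
\begin{proof}
Additivity is clear. The ring $\gr H_V$ embeds into its localization at $\mf p$, which has length $p^r$. This gives (1).

For (2), let $N'$ be the image of $N_1$, let $\Lambda$ be a lattice of $N_2$, and put $\Sigma=\Lambda\cap N'[t^{\pm1}]$. As $\Lambda/\Sigma$ is a lattice of $N_3$, we have $e(N_2)=\len(\Sigma/t\Sigma)_{\mf p}+e(N_3)$. This proves the first inequality. Choose finitely many homogeneous elements of $\Sigma$ that generate $(\Sigma/t\Sigma)_{\mf p}$, and that generate $N'$ at $t=1$. They generate a lattice of $N'$, whence $\len(\Sigma/t\Sigma)_{\mf p}\leq e(N')\leq e(N_1)$.
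\end{proof}

Division rings will be obtained from the following result (see also \cite[\S1]{jl}).

\begin{thm}[Malcolmson \cite{malc}]\label{thm:malc}
Let $H$ be a ring, and let $\rho$ assign a non-negative integer to each finitely presented $H$-module. Suppose that $\rho(H)=1$, that $\rho$ is additive on direct sums, and that it satisfies the inequalities of Lemma~\ref{lem:mult}(2). Then there is a homomorphism from $H$ to a division ring $D$ such that $\rho(N)=\dim_D(D\otimes_HN)$ for all such $N$.
\end{thm}

\section{Hilbert series}

\subsection{Infinitely many variables}\label{sec:K}
When $\dim\g=\infty$, the module $\gr N$ need not be finitely presented. Nevertheless, the numerator of its Hilbert series makes sense to any finite order at $1$, as we now explain.

Modules will be graded by a group $\Gamma$ of Laurent monomials, whose elements we call \textbf{weights}. Let $\g\subseteq S$ have weight $\tau$. Let $K\supseteq k$ be a field, and let $C$ be a polynomial $K$-algebra on finitely many homogeneous variables. We assume that some homomorphism $\Gamma\to\Z$ is positive on $\tau$ and on the weights of these variables; this holds for each grading to which we apply the construction.

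A finitely presented graded module over a polynomial ring involves only finitely many variables, so it has a finite graded free resolution. Its \textbf{$K$-polynomial} is the alternating sum, in $\Z[\Gamma]$, of the weights of the free generators. With finitely many variables, this is the Hilbert series multiplied by $\prod(1-\gamma)$, where $\gamma$ runs over the weights of the variables.

Fix an integer $c\geq1$ and a basis $(b_i)$ of $\g$. Let $K^\natural=K(\eta_{ij})$, where the $\eta_{ij}$ are indeterminates and $1\leq j\leq c$. Let $X_1,\dots,X_c$ be variables of weight $\tau$, and consider
\[C\otimes S\longrightarrow C^\natural:=K^\natural\otimes_KC[X_1,\dots,X_c],\qquad b_i\mapsto\sum_j\eta_{ij}X_j .\]
This map becomes flat after inverting any $X_j$: one can then solve for the $\eta_{ij}$, so the target is a localization of a polynomial ring over $C\otimes S$. For a graded $C\otimes S$-module $M$, let $M^\natural$ be its extension of scalars to $C^\natural$. Let $\widetilde M$ be the associated graded sheaf on the complement of $\{X_1=\dots=X_c=0\}$ in $\operatorname{Spec}C^\natural$. The functor $M\mapsto\widetilde M$ is exact.

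\begin{defin}
The module $M$ is \textbf{admissible} if $\widetilde M$ is coherent. In this case its \textbf{class}
\[[M]_C\in\Z[\Gamma]/(1-\tau)^c\]
is the $K$-polynomial of any finitely generated graded $C^\natural$-module with sheaf $\widetilde M$.
\end{defin}

Finitely generated graded $C^\natural$-modules supported on $X_1=\dots=X_c=0$ have $K$-polynomial divisible by $(1-\tau)^c$. Hence the class is well defined, and additive on exact sequences. Since $C^\natural$ is Noetherian, all subquotients of finitely generated modules are admissible. The class of a finitely presented module is represented by its $K$-polynomial.

\begin{lem}\label{lem:class}
Let $M$ be a finitely generated graded $C\otimes S$-module.
\begin{enumerate}
\item If $M=F/Z$, with $F$ finitely generated, then there is a finite set of homogeneous elements of $Z$ such that $[F/Z']_C=[M]_C$ for each graded submodule $Z'\subseteq Z$ containing it.
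\item If a power of $\mf p$ kills $M$, then $(1-\tau)^r$ divides $[M]_C$. If $M=C\otimes\gr N$, with $N$ as in \S\ref{sec:partial}, then $[M]_C=(1-\tau)^rh(\tau)$ for a Laurent polynomial $h$ with $h(1)=e(N)$.
\item Let $C=C'[t]$, with $t$ of weight $\beta$. Then $\ker(t|_M)$ is admissible over $C'\otimes S$, and
\[[M]_C=[M/tM]_{C'}-\beta\,[\ker(t|_M)]_{C'}.\]
If $\beta$ is one of the free generators of $\Gamma$, then $[M]_C\big|_{\beta=1}=[M/(t-1)M]_{C'}$.
\item Let $C=C'[\Psi_1,\dots,\Psi_m]$, with all $\Psi_a$ of weight $\theta$, and let $J=(\Psi_1,\dots,\Psi_m)$. Then $[M]_C$ is a finite $\Z[\Gamma]$-linear combination of the classes $[J^nM/J^{n+1}M]_{C'}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The coherent sheaf $\widetilde Z$ is generated by finitely many homogeneous elements of $Z$.

(2) By (1), we may replace $M$, respectively $\gr N$, by a finitely presented module killed by the same power of $\mf p$. In the second case we may also preserve the localization at $\mf p$, as $S_{\mf p}$ is Noetherian. Filtering by powers of $\mf p$, we reduce to modules killed by $\mf p$. Their $K$-polynomial is $(1-\tau)^r$ times the one computed modulo $\mf p$, and the value of the latter at $1$ is the rank.

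(3) By exactness, it suffices to prove the formulas for $M^\natural$. Reduce a graded free resolution of $M^\natural$ modulo $t$, respectively modulo $t-1$, and note that $t-1$ is injective on graded modules.

(4) Let $\kappa_n$ be the $K$-polynomial of $J^nM^\natural/J^{n+1}M^\natural$ over $C'^{\natural}$; it represents $[J^nM/J^{n+1}M]_{C'}$. Record $n$ by a new variable $\nu$. The $K$-polynomial of the finitely generated module $\gr_JM^\natural$ is $G(\nu)=(1-\nu\theta)^m\sum_n\kappa_n\nu^n$, which is thus a polynomial in $\nu$. Comparing Hilbert series shows that $G(1)$ is the $K$-polynomial of $M^\natural$.
\end{proof}

\subsection{Two divisibility lemmas}
The first lemma is a numerical form of Kn\"orrer periodicity \cite{knorrer}.

\begin{lem}\label{lem:hyper}
Let $C=C'[\Psi_1,\dots,\Psi_m]$ be as in Lemma~\ref{lem:class}(4), and let $w_1,\dots,w_m\in K\otimes\g$ be linearly independent modulo $K\otimes V$. Let $M$ be an admissible $C\otimes S$-module killed by a power of $\mf p$. Suppose that $M$ has an endomorphism $T$ of weight $\mu$, where $\mu^p=\theta\tau$, with $T^p=\sum_a\Psi_aw_a$. Then
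\[[M]_C=(1-\tau)^r\big(\Phi(\mu)f_1+(1-\theta)^mf_2\big)\qquad\text{for some }f_1,f_2\in\Z[\Gamma].\]
\end{lem}
\begin{proof}
By additivity we may suppose that $\mf pM=0$, so that $M$ is a module over
\[B=(C\otimes S/\mf p)[T]\Big/\Big(T^p-\sum_a\Psi_aw_a\Big).\]
Replace $M$ by a finitely generated $B$-submodule with the same sheaf, and then, by Lemma~\ref{lem:class}(1), by a finitely presented $B$-module. We may now discard all but finitely many variables of $K\otimes S/\mf p$, keeping $w_1,\dots,w_m$ among them. Thus $B$ is Noetherian.

Put $B_j=B/(\Psi_1,\dots,\Psi_j)$. For $j<m$, inverting $\Psi_{j+1}$ allows us to eliminate $w_{j+1}$. Hence $B_j[\Psi_{j+1}^{-1}]$ is a localization of a polynomial ring, and its Grothendieck group $G_0$ of finitely generated graded modules is generated by free modules. The localization sequences
\[G_0(B_{j+1})\to G_0(B_j)\to G_0(B_j[\Psi_{j+1}^{-1}])\to0\]
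show that $G_0(B)$ is generated over $\Z[\Gamma]$ by $B_0,\dots,B_{m-1}$ and the image of $G_0(B_m)$. As $T$ is nilpotent in $B_m$, the last group is generated by the polynomial ring $B_m/(T)$. Finally, the $K$-polynomials of $B_j$ and $B_m/(T)$ are $(1-\tau)^r(1-\theta)^j\Phi(\mu)$ and $(1-\tau)^r(1-\theta)^m$.
\end{proof}

Euler characteristics of graded spaces with an operator $d$ satisfying $d^p=0$ naturally take values in $\Z[\zeta]$ (cf.\ Khovanov \cite{khov}). The second lemma, a variant of Cartier descent, extends this to some infinite-dimensional spaces.

\begin{lem}\label{lem:integral}
Let $k$ be algebraically closed. Let $A$ be a commutative graded $k$-algebra generated by finitely many elements $s_i$ of degrees $n_i\in\{1,\dots,p-1\}$, and let $\partial$ be a derivation of $A$ of degree $1$ with $\partial^p=0$. Assume that
\begin{equation}\label{eq:euler}
\text{no $k$-point $x\neq0$ of $\operatorname{Spec}A$ and no $\gamma\in k$ satisfy }(\partial s_i)(x)=\gamma n_is_i(x)\text{ for all }i.
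\end{equation}
Let $M$ be a finitely generated graded $A$-module with a $k$-linear operator $d$ of degree $1$ such that $d^p=0$ and $[d,f]=\partial f$ for $f\in A$. Then the Hilbert series $h_M(\lambda)$ has no pole at $\zeta$, and $h_M(\zeta)\in\Z[\zeta]$.
\end{lem}
\begin{proof}
Let $x\neq0$ be a $k$-point, and let $s$ be one of the generators, of degree $n$, with $s(x)\neq0$. We claim that some homogeneous $q\in A$ satisfies $q(x)=0$ and $(\partial q)(x)\neq0$. Otherwise, take $q=s_i$ if $s_i(x)=0$, and $q=s(x)^{n_i}s_i^n-s_i(x)^ns^{n_i}$ if $s_i(x)\neq0$. We get $(\partial s_i)(x)=\gamma n_is_i(x)$ with $\gamma=(\partial s)(x)/(ns(x))$, against \eqref{eq:euler}.

The element $\sigma=\partial^{p-1}(q^{p-1}s^j)$ takes the non-zero value $(p-1)!\,(\partial q)(x)^{p-1}s(x)^j$ at $x$, and its degree is prime to $p$ for $j=0$ or $j=1$. Hence there are homogeneous $\sigma_1,\dots,\sigma_l\in\partial^{p-1}A$, of degrees prime to $p$, whose only common zero is the origin. They commute with $d$, and $M$ is finitely generated over $k[\sigma_1,\dots,\sigma_l]$. Therefore so are the modules $M_j=\ker d^j/\ker d^{j-1}$, for $1\leq j\leq p$, and their Hilbert series have no pole at $\zeta$.

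If $\sigma=\partial^{p-1}f$, then $\sigma=\sum_id^{p-1-i}fd^i$ on $M$ by \eqref{eq:ad}. For $1\leq j<p$ this gives
\[\sigma\ker d^j\subseteq d^{p-j}M\subseteq d(\ker d^{j+1}).\]
So the cokernel of the injection $d:M_{j+1}\to M_j$ is killed by all the $\sigma_i$, and is finite-dimensional. It follows that $h_M-\Phi\,h_{M_p}\in\Z[\lambda^{\pm1}]$. Now evaluate at $\zeta$.
\end{proof}

\section{Jets}\label{sec:jets}
In this section $k$, $\g$ and $V$ are as in Theorem~\ref{thm:C}, with $r\geq1$. A derivation of a commutative ring acts on its tensor product with a vector space through the first factor.

\subsection{A vector field}
Let $R$ be the coordinate ring of $V^{p-1}$, namely
\[R=k[s_{ji}:0\leq j\leq p-2,\ 1\leq i\leq r],\qquad\deg s_{ji}=j+1,\]
and put $x_j=\sum_is_{ji}\otimes v_i\in R\otimes V$. The element
\[\psi=x_0^{[p]}+\ell(x_0,\dots,x_{p-2})\in R\otimes\g\]
is homogeneous of degree $p$. Write $\psi\equiv\sum_{a=1}^m\psi_a\otimes z_a$ modulo $R\otimes V$, where $z_1,\dots,z_m\in\g$ are linearly independent modulo $V$. Put
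\[I=(\psi_1,\dots,\psi_m),\qquad A=R/I.\]
For instance, if $p=2$, then the points of $A$ are the $v\in V$ with $v^{[2]}\in V$.

We want to use the vector field $x_0\mapsto x_1\mapsto\dots\mapsto x_{p-2}\mapsto-\psi$. As $\psi$ need not take values in $V$, we project it to $V$ along a generic complement. Let $S'=\Sym(\g^r)$, let $K$ be its field of fractions, placed in degree $0$, and let $\cO=K\otimes R$. For $z\in\g$, denote by $z^{(1)},\dots,z^{(r)}\in S'$ its $r$ copies. Consider the $\cO$-linear map
\[\varphi:\cO\otimes\g\to\cO^r,\qquad z\mapsto(z^{(1)},\dots,z^{(r)}).\]
It is bijective on $\cO\otimes V$, since the matrix $(v_i^{(j)})$ is invertible over $K$. Let $\pi$ be the projection onto $\cO\otimes V$ along $\ker\varphi$, and put
\[w_a=z_a-\pi z_a\in K\otimes\g,\qquad y=\psi-\pi\psi=\sum_a\psi_aw_a .\]
Define a $k$-derivation $\delta$ of $\cO$, of degree $1$, by
\[\delta\varphi(z)=\varphi([x_0,z])\quad(z\in\g),\qquad\delta x_j=x_{j+1}\quad(j<p-2),\qquad\delta x_{p-2}=-\pi\psi .\]

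\begin{lem}\label{lem:delta}
The derivation $\delta$ has the following properties.
\begin{enumerate}
\item For each $H_V$-module $N$, one has $(\delta+x_0)^p=\delta^p+y$ on $\cO\otimes N$.
\item $\delta^p(R)=0$, $\delta^p(\cO)\subseteq I\cO$, and $\delta(I)\subseteq I\cO$.
\item The derivation induced on $\cO/I\cO=K\otimes A$ preserves $A$. Its restriction $\partial$ to $A$ satisfies $\partial^p=0$ and \eqref{eq:euler}.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The element $x_0^p-x_0^{[p]}=\sum_is_{0i}^p\xi(v_i)$ acts as zero. By \eqref{eq:jac}, we get $(\delta+x_0)^p=\delta^p+\psi+\delta^{p-1}x_0=\delta^p+y$.

(2) Put $\nabla=\delta+\ad x_0$ on $\cO\otimes\g$. By construction, $\varphi\nabla=\delta\varphi$. On $\cO\otimes H_V$, the operator $\delta+x_0$ commutes with its $p$th power $\delta^p+y$, and this means that $\nabla y=\delta^px_0$. Hence
\[\varphi(\delta^px_0)=\varphi(\nabla y)=\delta\varphi(y)=0.\]
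As $\delta^px_0\in\cO\otimes V$, we conclude that $\delta^px_0=0$ and $\nabla y=0$. Since $x_j=\delta^jx_0$, the derivation $\delta^p$ vanishes on $R$.

Applying (1) to the adjoint module, we get $\nabla^p=\delta^p+\ad y$. So $\delta^p\varphi(z)=\varphi([y,z])$ has entries in $I\cO$ for all $z\in\g$, and $\delta^p(\cO)\subseteq I\cO$. Finally, $\nabla y=0$ reads $\sum_a\delta(\psi_a)w_a=-\sum_a\psi_a\nabla w_a$. The $w_a$ are linearly independent over $K$, whence $\delta\psi_a\in I\cO$.

(3) Modulo $I$ one has $y=0$, and so $\delta x_{p-2}=-\psi\in A\otimes V$. Thus $A$ is preserved, and $\partial^p=0$ by (2). Suppose that a non-zero point $x=(a_0,\dots,a_{p-2})\in V^{p-1}$ and a scalar $\gamma$ violate \eqref{eq:euler}. Then
\[a_{j+1}=\gamma(j+1)a_j\quad(j<p-2),\qquad-\psi(x)=\gamma(p-1)a_{p-2}.\]
Hence $a_j=j!\,\gamma^ja_0$ and $a_0\neq0$. The $a_j$ commute, so that $\psi(x)=a_0^{[p]}$. By Wilson's theorem, $a_0^{[p]}=\gamma^{p-1}a_0$, which contradicts the hypothesis on $V$.
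\end{proof}

\subsection{Modules with a connection}
We record the degree in $R$ by the weight $\lambda$, and extend $\delta$ to $\cO\otimes S$ by $\delta z=[x_0,z]$ for $z\in\g$.

\begin{prop}\label{prop:conn}
Let $\Gamma$ be freely generated by $\lambda$ and $\tau$. Let $M$ be a finitely generated graded $\cO\otimes S$-module with $IM=0$. Suppose that $M$ has a $k$-linear operator $d$ of weight $\lambda$ such that $d^p=0$ and $[d,f]=\delta f$ for $f\in\cO\otimes S$. Then $[M]_{\cO}\big|_{\lambda=\zeta}$ is divisible by $p^r$ in $\Z[\zeta][\tau^{\pm1}]/(1-\tau)^c$.
\end{prop}
\begin{proof}
Put $P=S'\otimes S=\Sym(\g^{r+1})$. The derivation $\delta$ acts on $A\otimes P$, and on each copy of $A\otimes\g$ it is given by $\nabla=\partial+\ad x_0$. As $y=0$ modulo $I$, we have $\nabla^p=0$ there. So $\delta^p=0$ on $A\otimes P$, and the ring $\mathcal D=(A\otimes P)[d;\delta]/(d^p)$ is free of rank $p$ over $A\otimes P$.

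Homogeneous generators of $M$ define a map $F\to M$ from a free $\mathcal D$-module of finite rank, which is surjective after applying $K\otimes_{S'}-$. By Lemma~\ref{lem:class}(1), the quotient $X$ of $F$ by a suitable finitely generated graded $\mathcal D$-submodule of the kernel satisfies $[K\otimes_{S'}X]_{\cO}=[M]_{\cO}$.

The module $X$ is finitely presented over the polynomial ring $R\otimes P$. Choose a finite graded free resolution of it; Schreyer's construction provides one even though the variables of $S'$ have trivial weight. Applying $K\otimes_{S'}-$ to it gives a resolution of $K\otimes_{S'}X$, while applying $k\otimes_P-$ gives a complex of free $R$-modules with homology $\Tor^P_\bullet(k,X)$. Therefore $[M]_{\cO}$ is represented by
\begin{equation}\label{eq:tor}
\prod_{j=1}^{p-1}(1-\lambda^j)^r\cdot\sum_i(-1)^ih_{\Tor_i^P(k,X)}(\lambda,\tau).
\end{equation}

The same groups are the homology of the Koszul complex $X\otimes_A\bigwedge_A^\bullet(A\otimes\g^{r+1})$. The operator $d\otimes1+1\otimes\nabla$ commutes with the Koszul differential, and its $p$th power is zero by the Leibniz rule. So Lemma~\ref{lem:integral} applies to each of the finitely many $\tau$-homogeneous components of $\Tor_i^P(k,X)$. At $\lambda=\zeta$, the sum in \eqref{eq:tor} thus lies in $\Z[\zeta][\tau^{\pm1}]$, and the product equals $p^r$.
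\end{proof}

\section{Zero divisors in restricted envelopes}

\subsection{Fields that are not algebraically closed}
We begin with the smallest example. The Lie algebra $\mf h$ below is taken from \cite[\S4]{blumer}.

\begin{exam}\label{ex:F2}
Let $k=\F_2$ and $\mf h=\langle x,y\mid[x,y]+x^{[2]},\ [x,y]+y^{[2]}\rangle$. The element $z=[x,y]$ is central, and $x,y,z,z^{[2]},\dots$ is a basis of $\mf h$. Since $x^{[2]}=y^{[2]}=(x+y)^{[2]}=z$, the algebra $\mf h$ is torsion-free, and so is $\mf h\times\mf h$. In $u(\mf h)$, the element $a=xy$ satisfies $a^2=x(xy+z)y=z^2+za$. Hence $b=a\otimes z+z\otimes a$ satisfies
\[b\,(b+z\otimes z)=0\qquad\text{in }u(\mf h\times\mf h)=u(\mf h)\otimes u(\mf h),\]
and both factors are non-zero.
\end{exam}

This is the case $k'=\F_4$ of a construction that works for any finite extension, separable or not.

\begin{lem}\label{lem:hidden}
Let $k'/k$ be a field extension of finite degree $n\geq2$. There is a finitely generated, positively graded, torsion-free restricted Lie $k$-algebra $\mf h$, nilpotent of class at most $p$, such that:
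\begin{enumerate}
\item $\mf h$ has a central free abelian restricted subalgebra $\mf c$ of finite codimension;
\item $k'\otimes\mf h$ contains an element $\varepsilon\neq0$ with $\varepsilon^{[p]}=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $W=\Hom_k(k',k)$, and let $\mf f$ be the free restricted Lie algebra on $W$, inside the tensor algebra. Let $\varepsilon\in k'\otimes W=\Hom_k(k',k')$ be the identity map. If we regard $W^{\otimes p}$ as the space of $p$-linear forms on $k'$, then $\varepsilon^{[p]}=\varepsilon^{\otimes p}\in k'\otimes\mf f_p$ is the multiplication map $(a_1,\dots,a_p)\mapsto a_1\cdots a_p$. Hence the forms
\[(a_1,\dots,a_p)\mapsto\chi(a_1\cdots a_p),\qquad\chi\in W,\]
make up a subspace $\mf r\subseteq\mf f_p$, and $\varepsilon^{[p]}\in k'\otimes\mf r$.

On the other hand, no non-zero $w\in W$ has $w^{[p]}\in\mf r$. Indeed, suppose that $w(a_1)\cdots w(a_p)=\chi(a_1\cdots a_p)$ identically. As $n\geq2$, we can take $0\neq a_1\in\ker w$. This gives $\chi=0$, and then $w=0$.

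Put $\mf n=\mf f/(\mf r+\mf f_{>p})$, and choose a homogeneous basis $(b_i)$ of $\mf n_2\oplus\dots\oplus\mf n_p$. Let $\mf z$ be free abelian on generators $c_i$ of degree $p\deg b_i$. Let $\omega:\mf n\to\mf z$ be the $p$-semilinear map with $\omega(W)=0$ and $\omega(b_i)=c_i$. We define $\mf h$ to be the Lie algebra $\mf n\times\mf z$ with the $p$-map
\[(x,z)\mapsto\big(x^{[p]},\ \omega(x)+z^{[p]}\big).\]
It is graded, generated by $W$, and nilpotent of class at most $p$, and it satisfies (2). The central subalgebra $\mf c=\mf n_p\times\mf z$ is free abelian on the $b_i$ of degree $p$ and the $c_i$ with $\deg b_i<p$. This gives (1).

The $p$-map of $\mf h$ takes values in $\mf c$. Suppose that it kills $(x,z)$. In $\mf n$ we have $x^{[p]}=w^{[p]}$, where $w$ is the degree-$1$ component of $x$, and so $w=0$. Moreover, $\omega(x)$ is linear in the $c_i$, while $z^{[p]}$ only involves their higher powers. Thus both vanish, and $x=0=z$. As $\mf c$ is torsion-free, so is $\mf h$.
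\end{proof}

\begin{prop}\label{prop:counter}
Let $\mf h$ be as in Lemma~\ref{lem:hidden}, and let $q$ be an integer with $p^q>n$. Then the direct power $\mf h^q$ is torsion-free, and $u(\mf h^q)$ is not a domain.
\end{prop}
\begin{proof}
The first claim follows by projecting to the factors. The ring $H=u(\mf h^q)$ is free of some finite rank $\varrho$ over the central polynomial ring $u(\mf c^q)$, and $H'=k'\otimes H$ has rank $n\varrho$ over the same ring.

Let $\varepsilon_1,\dots,\varepsilon_q$ be the copies of $\varepsilon$. Then $H'$ is free as a right module over the local algebra $B=k'[\varepsilon_1,\dots,\varepsilon_q]/(\varepsilon_1^p,\dots,\varepsilon_q^p)$, whose socle is spanned by $f=\prod_j\varepsilon_j^{p-1}$. A composition series of $B$ gives a filtration of $H'$ with $p^q$ factors, each isomorphic to $H'\otimes_Bk'\simeq H'f$. So $H'f$ has rank $n\varrho/p^q<\varrho$ over $u(\mf c^q)$, and the map $H\to H'f$, $a\mapsto af$, kills some $a\neq0$. Expand $f$ in a $k$-basis of $k'$. Any non-zero coefficient $b\in H$ satisfies $ab=0$.
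\end{proof}

\subsection{Algebraically closed fields}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may suppose that $r\geq1$. We use the notation of \S\ref{sec:jets}, and take $c=r+m+1$ in \S\ref{sec:K}. Let $N_0$ be a finite-dimensional subspace generating $N$.

\smallskip
\emph{Step 1: a lattice with two parameters.} Grade $E=\cO\otimes N[t_1^{\pm1},t_2^{\pm1}]$ by the monomials in $\lambda,\alpha,\beta$, which record the degrees in $R$, $t_1$, $t_2$, respectively. Consider the operators
\[\hat z=t_1^pt_2\,z\quad(z\in\g),\qquad\Psi_a=t_2^{-1}\psi_a,\qquad T=t_1(\delta+x_0),\]
whose weights are
\[\tau=\alpha^p\beta,\qquad\theta=\lambda^p\beta^{-1},\qquad\mu=\lambda\alpha .\]
Note that $\mu^p=\theta\tau$. We extend $z\mapsto\hat z$ by $\cO$-linearity. Let $B$ be the subring of $\cO\otimes H_V[t_1^{\pm1},t_2^{\pm1}]$ generated by $\cO$, $t_1$, $t_2$, the $\Psi_a$ and the $\hat z$, and put
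\[\Lambda=\sum_{j=0}^{p-1}B\,T^jN_0\subseteq E.\]
For $z,z'\in\g$, $v\in V$ and $f\in\cO$ we have
\begin{gather}
[\hat z,\hat z']=t_1^pt_2\,\widehat{[z,z']},\qquad\hat v^p=(t_1^pt_2)^{p-1}\,\widehat{v^{[p]}},\label{eq:rel1}\\
[T,f]=t_1\delta f,\qquad[T,\hat z]=t_1\widehat{[x_0,z]},\qquad[T,\Psi_a]\in t_1\sum_b\cO\Psi_b,\label{eq:rel2}
\end{gather}
the last relation because $\delta(I)\subseteq I\cO$. By Lemma~\ref{lem:delta}(1),
\[T^p=\sum_a\Psi_a\hat w_a+t_1^p\delta^p.\]
The operator $\delta^p$ kills $N_0$. Since $\delta^p(R)=0$, it commutes with $T$, with the $\Psi_a$, and with $\hat z$ for $z\in\g$. Moreover, $\delta^p(\cO)\subseteq I\cO\subseteq t_2B$. Hence $\delta^p\Lambda\subseteq t_2\Lambda$. Together with \eqref{eq:rel2}, this shows that $T\Lambda\subseteq\Lambda$ and
\begin{equation}\label{eq:Tp}
\Big(T^p-\sum_a\Psi_a\hat w_a\Big)\Lambda\subseteq t_1t_2\Lambda .
\end{equation}

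\smallskip
\emph{Step 2: its class.} Let $C=\cO[\Psi_1,\dots,\Psi_m]$ be the polynomial ring on variables named after the operators $\Psi_a$, and let $z\in\g$ act as $\hat z$. By \eqref{eq:rel1}, $\Lambda/t_1\Lambda$ is a finitely generated $C[t_2]\otimes S$-module, and $\Lambda/t_2\Lambda$ is a finitely generated $C[t_1]\otimes S$-module. Put
\[M_0=\Lambda/(t_1\Lambda+t_2\Lambda),\qquad M_1=(t_1\Lambda\cap t_2\Lambda)/t_1t_2\Lambda .\]
Multiplication by $t_2$ identifies the kernel of $t_2$ on $\Lambda/t_1\Lambda$ with $M_1$, and the same holds with the indices exchanged. So Lemma~\ref{lem:class}(3) gives
\begin{equation}\label{eq:kappa}
\kappa:=[M_0]_C-[M_1]_C=[\Lambda/t_1\Lambda]_{C[t_2]}=[\Lambda/t_2\Lambda]_{C[t_1]}.
\end{equation}
By \eqref{eq:rel1}, a power of $\mf p$ kills $M_0$ and $M_1$. By \eqref{eq:rel2} and \eqref{eq:Tp}, the operator $T$ acts on both as a $C\otimes S$-linear map with $T^p=\sum_a\Psi_aw_a$. Lemma~\ref{lem:hyper} yields $f_1,f_2\in\Z[\lambda^{\pm1},\alpha^{\pm1},\beta^{\pm1}]$ such that
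\begin{equation}\label{eq:shape}
\kappa\equiv(1-\tau)^r\big(\Phi(\lambda\alpha)f_1+(1-\lambda^p\beta^{-1})^mf_2\big)\pmod{(1-\tau)^c}.
\end{equation}
We shall compute $f_2(\zeta,1,1)$ in two ways.

\smallskip
\emph{Step 3: the specialization $\beta=1$.} Here $\tau=\alpha^p$. Let $\bar B$ and $\bar\Lambda\subseteq\cO\otimes N[t_1^{\pm1}]$ be the images of $B$ and $\Lambda$ under $t_2\mapsto1$. As $\Lambda$ is graded, $\bar\Lambda\simeq\Lambda/(t_2-1)\Lambda$. On this module $\Psi_a-\psi_a$ acts as zero. Hence \eqref{eq:kappa} and Lemma~\ref{lem:class}(3) give
\[\kappa|_{\beta=1}=[\bar\Lambda/t_1\bar\Lambda]_C=(1-\lambda^p)^m[\bar\Lambda/t_1\bar\Lambda]_{\cO}.\]

The ring $\bar B$ is generated by $\cO$, $t_1$ and $t_1^p\g$. So the submodule $\Lambda'=\bar BN_0$ contains $t_1^n\bar\Lambda$ for some $n$, and $\Lambda'/t_1\Lambda'=\cO\otimes\gr N$. By \eqref{eq:lattice},
\[[\bar\Lambda/t_1\bar\Lambda]_{\cO}=[\cO\otimes\gr N]_{\cO}+(1-\alpha)\sum_i[Q_i]_{\cO},\]
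where the $Q_i$ are finitely generated $\cO\otimes S$-modules killed by a power of $\mf p$. By Lemma~\ref{lem:class}(2), the right-hand side equals $(1-\tau)^rh(\lambda,\alpha)$ for a Laurent polynomial $h$ with $h(\lambda,1)=e(N)$.

We compare this with \eqref{eq:shape} and substitute $\lambda=\zeta\alpha^{-1}$. Then $\Phi(\lambda\alpha)=0$ and $\lambda^p=\tau^{-1}$, so that
\[(1-\tau)^r(1-\tau^{-1})^m\big(f_2(\zeta\alpha^{-1},\alpha,1)-h(\zeta\alpha^{-1},\alpha)\big)\equiv0\pmod{(1-\tau)^{r+m+1}}\]
in the domain $\Z[\zeta][\alpha^{\pm1}]$. Cancelling $(1-\tau)^{r+m}$ and putting $\alpha=1$, we obtain
\begin{equation}\label{eq:value}
f_2(\zeta,1,1)=e(N).
\end{equation}

\smallskip
\emph{Step 4: the specialization $\alpha=1$.} Here $\tau=\beta$. By \eqref{eq:kappa} and Lemma~\ref{lem:class}(3), we have $\kappa|_{\alpha=1}=[M]_C$, where
\[M=\Lambda/(t_2\Lambda+(t_1-1)\Lambda).\]
This module is killed by $I$, because $\psi_a=t_2\Psi_a$. Let $J=(\Psi_1,\dots,\Psi_m)$. By \eqref{eq:rel2}, the operator induced by $T$ preserves each $J^nM$, and by \eqref{eq:Tp} its $p$th power maps $J^nM$ into $J^{n+1}M$. So on $J^nM/J^{n+1}M$ it induces an operator $d$ of weight $\lambda$ with $d^p=0$. By \eqref{eq:rel2} again, $[d,f]=\delta f$ for all $f\in\cO\otimes S$.

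Proposition~\ref{prop:conn} and Lemma~\ref{lem:class}(4) now show that $\kappa|_{\lambda=\zeta,\,\alpha=1}$ is divisible by $p^r$ in $\Z[\zeta][\tau^{\pm1}]/(1-\tau)^{r+m+1}$. By \eqref{eq:shape} and \eqref{eq:value}, this element is
\[(1-\tau)^r(1-\tau^{-1})^mf_2(\zeta,1,\tau)=(-1)^m\,e(N)\,(1-\tau)^{r+m}.\]
The powers $(1-\tau)^i$, with $0\leq i\leq r+m$, form a $\Z[\zeta]$-basis of that ring. Therefore $e(N)\in p^r\Z[\zeta]\cap\Z=p^r\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The implications (4)$\implies$(3) and (2)$\implies$(1) are obvious. A non-zero $p$-algebraic element generates a finite-dimensional subalgebra of $u(\g)$ with non-zero augmentation ideal. Such a subalgebra is not a domain, so (3) implies (2).

Assume (1), and let $V\subseteq\g$ be a finite-dimensional subspace. By Theorem~\ref{thm:C} and Lemma~\ref{lem:mult}, the function $\rho=e/p^{\dim V}$ satisfies the hypotheses of Theorem~\ref{thm:malc}. Let $H_V\to D_V$ be the resulting homomorphism to a division ring. If $0\neq a\in H_V$, then $\rho(H_V/H_Va)<1$, and so $D_V/D_Va=0$. Thus $H_V\to D_V$ is injective.

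Choose an ultrafilter on the set of finite-dimensional subspaces of $\g$ that contains all the sets $\{V:V\supseteq V_0\}$. The corresponding ultraproduct $D$ of the $D_V$ is a division ring. An element of $U(\g)$ vanishes in $D$ if and only if it vanishes in some $H_V$, that is, if and only if it vanishes in $u(\g)$. Hence $u(\g)$ embeds into $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Theorem~\ref{thm:B} shows that (1) implies (2), and clearly (2)$\implies$(3)$\implies$(4). If $k$ is not algebraically closed, then it has a proper finite extension, and (4) fails by Proposition~\ref{prop:counter}.
\end{proof}

Over an arbitrary field, Theorem~\ref{thm:B} applies whenever the absence of torsion survives extension of scalars.

\begin{cor}
Let $k$ be any field of characteristic $p$, with algebraic closure $\bar k$. Then $u(\g)$ embeds into a division ring in each of the following cases:
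\begin{enumerate}
\item The restricted Lie algebra $\bar k\otimes\g$ is torsion-free.
\item The restricted Lie algebra $\g$ is positively graded, and the trivial $u(\g)$-module has finite projective dimension.
\end{enumerate}
\end{cor}
\begin{proof}
Case (1) follows from the inclusion $u(\g)\subseteq u(\bar k\otimes\g)$. The hypotheses of (2) pass to $\bar k\otimes\g$. If this graded algebra were not torsion-free, it would contain some $x\neq0$ with $x^{[p]}=0$. Its envelope would then be free over $\bar k[x]/(x^p)$, over which the trivial module has infinite projective dimension. Hence (2) implies (1).
\end{proof}

Case (2) covers, for instance, the twisted right-angled Artin Lie algebras of special mixed graphs, whose cohomological dimension is computed in \cite[\S4]{blumer}.

\end{document}
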